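\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage[hmargin=2cm,vmargin=2cm]{geometry}
\usepackage{hyperref}

\newcommand{\mbC}{\mathbb C}
\newcommand{\mbE}{\mathbb E}
\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\rt}{\mathrm{rt}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\numberwithin{equation}{section}

\title[DR cycles and holomorphic forms]{Double ramification cycles and holomorphic forms on the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the moduli space $\oM_{g,n}$ has no nonzero holomorphic $p$-forms for $0<p<\frac{29}{16}g$. More precisely, for $g\ge 2$ every holomorphic form of degree $p>0$ is a sum of pull-backs from the spaces $\oM_{g,k}$ with $2g+k\le\frac{32}{29}p$. The main tool is the push-forward of a double ramification relation along a forgetful map.
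\end{abstract}

\maketitle

\section{Introduction}

Let $\oM_{g,n}$ be the moduli stack of stable $n$-pointed complex curves of genus $g$. Integrals of tautological classes on $\oM_{g,n}$ can be computed explicitly. For example, A.~Buryak~\cite{Bur17} obtained a closed formula for the integrals of the $\psi$-classes by pushing double ramification cycles forward along forgetful maps. Much less is known about the rest of the cohomology. Its most basic elements are the holomorphic forms
$$
H^0(\oM_{g,n},\Omega^p)=H^{p,0}(\oM_{g,n}),\qquad p>0.
$$
They are the source of the non-tautological algebraic cycles of~\cite{GP03} and of the non-tautological cohomological field theories of~\cite{PZ19}. In this paper we use double ramification cycles to bound the set of pairs $(g,n)$ where forms of a given degree can first appear.

In low degrees the answer is known. There are no forms for $1\le p\le 10$ (see~\cite{AC98,BFP24,CLP23}), and the forms of degree $p\le 18$ are classified in~\cite{CLPW25}. For arbitrary $p$, Harer stability and the Madsen--Weiss theorem~\cite{Har85,MW07} give vanishing for $p$ up to roughly $\frac{2}{3}g$, and the secondary stability theorem of~\cite{GKRW19} concerns degrees below~$g$. E.~Arbarello and M.~Cornalba~\cite{AC98} showed that a class of degree less than $2g-2+n$ is determined by its restriction to the boundary. This does not give vanishing, because in large genus the boundary strata carry forms already in degree~$11$. Our main result says that vanishing nevertheless holds in almost all of their range.

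\begin{theorem}\label{theorem:main}
Let $g\ge 2$, $n\ge 0$ and $p>0$. Every holomorphic $p$-form on $\oM_{g,n}$ is a sum of pull-backs, under forgetful maps, of holomorphic forms on the spaces $\oM_{g,k}$ with
\begin{gather}\label{eq:main}
2g+k\le\frac{32}{29}\,p.
\end{gather}
In particular, $H^0(\oM_{g,n},\Omega^p)=0$ for $0<p<\frac{29}{16}g$ and all $n$.
\end{theorem}

For $p=17$ the bound~\eqref{eq:main} is attained. For $p=19$ it implies that there are no forms in genus $g\ge 3$; the case of $\oM_{3,15}$ was left as a conjecture in~\cite{CLPW25}. We do not claim that the constant is optimal for large $p$. Its value reflects the fact that $\oM_g$ is known to be rationally connected for $g\le 15$, and we have not been able to replace the right-hand side of~\eqref{eq:main} by $p+O(1)$. The theorem also says nothing about the Hodge types $(p,q)$ with $p,q>0$.

The proof goes as follows. We restrict a form to the boundary repeatedly and keep track of the number $2g+k$, where $k$ counts the marked points on which the form really depends. Most restrictions do not decrease this number, and for them we can argue by induction. The exception is the restriction to curves with an elliptic tail. If the result does not depend on the point where the tail is attached, then a form of small degree either vanishes or extends to arbitrarily large genus, and the latter contradicts the Madsen--Weiss theorem. If it does depend on this point, then each tail loses one unit of $2g+k$. To recover the loss we use the device of~\cite{Bur17}: we add auxiliary marked points to a double ramification class, extract a coefficient and forget the points. The resulting identity, Proposition~\ref{proposition:DR}, shows that each tail lowers by one the power of the theta class that annihilates the form. Positivity then bounds the degree.

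The induction over the boundary goes back to~\cite{AC98}. The view of holomorphic forms as a functor on finite sets is taken from~\cite{CLPW25}. Extracting relations from powers of the theta class is a standard method in the tautological ring~\cite{RW12,CGJZ18}, and our use of positivity is modeled on the deduction of Diaz's bound in~\cite{Loo95}.

Section~\ref{section:forms} introduces the operations on forms. In Section~\ref{section:DR} we derive the identity and the resulting degree bound. Theorem~\ref{theorem:main} is proved in Section~\ref{section:proof}, and Section~\ref{section:examples} discusses low degrees.


\section{Operations on holomorphic forms}\label{section:forms}

By a \emph{form of genus $g$} we mean a holomorphic form of positive degree on $\oM_{g,I}$, for some finite set $I$. We call the elements of $I$ its \emph{variables}. Forms are closed, and we identify them with their cohomology classes. All forms of genus $0$ vanish. A nonzero form remains nonzero in the cohomology of any dense Zariski open substack, because Gysin images have no component of type $(p,0)$.

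For $g\ge 1$ let $\cC_g^I$ be the stack of smooth curves of genus $g$ with points indexed by $I$, not necessarily distinct. Let $\cM^{\rt}_{g,I}\subset\oM_{g,I}$ be the locus of curves with rational tails. The map $\cM^{\rt}_{g,I}\to\cC_g^I$ is proper and birational, so forms descend to $\cC_g^I$. Any map $I\to J$ gives a map $\cC_g^J\to\cC_g^I$, and we call the pull-back along it a \emph{substitution}. A substitution takes forms to forms, since it is a composition of forgetful pull-backs and restrictions to divisors of rational tails. We identify a form with its forgetful pull-backs, so we can always add dummy variables.

For a variable $x$, choose a new variable $x'$ and put
$$
D_x\omega:=\omega-\omega|_{x=x'}.
$$
We will use the following terminology.
\begin{itemize}
\item The form $\omega$ \emph{involves} $x_1,\ldots,x_q$ if $D_{x_1}\cdots D_{x_q}\omega\ne 0$. The largest such $q$ is the \emph{order} of~$\omega$.
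\item The form $\omega$ \emph{has depth $k$} if there are $k$ disjoint pairs of variables $(w_i,w_i')$ such that $\omega|_{w_i=w_i'}=0$ for each $i$. We do not require $k$ to be maximal.
\end{itemize}
Note that $D_{x_1}\cdots D_{x_q}\omega$ has depth $q$.

Let $\mbE$ be the Hodge bundle. The coefficient of $dx_1\wedge\cdots\wedge dx_q$ in a $p$-form $\omega$ on $\cC_g^I$ is a $(p-q)$-form in the remaining variables with values in $\mbE^{\otimes q}$. We call it the \emph{symbol} of $\omega$ in $x_1,\ldots,x_q$.

\begin{lemma}\label{lemma:symbol}
Let $\omega$ be a form of genus $g\ge 1$ and degree $p$.
\begin{enumerate}
\item The form $\omega$ involves $x_1,\ldots,x_q$ if and only if its symbol in these variables is nonzero. In this case $q\le p$. If, moreover, $D_{x_1}\cdots D_{x_q}\omega$ is invariant under permutations of the pairs $(x_i,x_i')$, then $q\le g$.
\item Suppose that $\omega$ involves $x_1,\ldots,x_q$, $q\ge 0$, and has depth $k$ with respect to pairs $(w_i,w_i')$ disjoint from these variables. Then $\omega$ involves $x_1,\ldots,x_q,w_1,\ldots,w_k$.
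\item If $g\ge 2$ and $\omega$ has order at most $k$, then $\omega$ is a sum of forms each of which is pulled back from a space with at most $k$ marked points.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\pi\colon\cC_g^I\to\cC_g^{I\setminus\{x\}}$ be the projection and $\omega_\pi$ its relative canonical bundle. The exact sequence
$$
0\to\pi^*\Omega^p\to\Omega^p\to\pi^*\Omega^{p-1}\otimes\omega_\pi\to 0
$$
shows that the symbol in $x$ vanishes if and only if the form is a pull-back under $\pi$, that is, if and only if it is killed by $D_x$. The same holds for forms with values in a tensor power of $\mbE$. Operations in different variables commute up to sign, so we can replace the operators $D_{x_i}$ by symbols one at a time. Under the invariance assumption the symbol takes values in $\Lambda^q\mbE$, because the differentials $dx_i$ anticommute.

(2) A nonzero form that vanishes at $w_1=w_1'$ is not killed by $D_{w_1}$, and applying $D_{w_1}$ preserves the vanishing for the other pairs. It remains to iterate.

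(3) Let $K_x$ be the pull-back of the $\psi$-class from $\oM_{g,\{x\}}$ and let $\pi_x$ forget $x$. The operator $P_x\omega:=\frac{1}{2g-2}\pi_x^*\pi_{x*}(K_x\omega)$ preserves the Hodge type, so it acts on forms. The operators $P_x$ commute and satisfy $(1-P_x)\omega=P_{x'}D_x\omega$, as one checks by base change on the spaces $\cC_g^I$. Therefore, in the decomposition
$$
\omega=\sum_{A\subset I}\prod_{x\in A}(1-P_x)\prod_{x\notin A}P_x\,\omega
$$
the terms with $|A|>k$ vanish. The term indexed by $A$ is pulled back from $\oM_{g,A}$.
\end{proof}

We now turn to the boundary. Denote by $\xi\omega(a,b)$ the pull-back of $\omega$ under the gluing map $\oM_{g-1,I\sqcup\{a,b\}}\to\oM_{g,I}$. It is symmetric in $a$ and $b$. Define
$$
\sigma\omega(x):=\xi\omega(x,x),\qquad \tau\omega:=D_x\big(\sigma\omega(x)\big).
$$
Thus $\sigma$ is the restriction to curves with a nodal elliptic tail attached at $x$. The operations $\xi$, $\sigma$ and $\tau$ lower the genus by one and introduce new variables. They commute with each other and with substitutions in the old variables. In particular, they preserve the depth, and $\tau$ raises it by one. For every old variable $w$ we have the \emph{bridge relation}
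\begin{gather}\label{eq:bridge}
\xi\omega(a,b)|_{w=a}=\xi\omega(a,b)|_{w=b}.
\end{gather}
Indeed, both sides are the restriction of $\omega$ to the curves in which $w$ lies on a rational component meeting the rest of the curve at $a$ and $b$.

We say that a form $\omega$ is
\begin{itemize}
\item \emph{linear}, if $2\,\xi\omega(a,b)=\sigma\omega(a)+\sigma\omega(b)$;
\item \emph{indecomposable}, if its pull-back under any gluing map $\oM_{g_1,I_1\sqcup\{a\}}\times\oM_{g_2,I_2\sqcup\{b\}}\to\oM_{g,I}$ has no K\"unneth component of bidegree $(p_1,p_2)$ with $p_1,p_2>0$;
\item \emph{elementary}, if it is linear and indecomposable;
\item \emph{cuspidal}, if it vanishes on the normalization of each component of $\oM_{g,I}\setminus\cM^{\rt}_{g,I}$.
\end{itemize}

\begin{lemma}\label{lemma:elementary}
\begin{enumerate}
\item If $D_aD_b\,\xi\omega(a,b)=0$, then $\omega$ is linear.
\item Elementary forms are preserved by linear combinations, by substitutions and by $\xi$, $\sigma$, $\tau$.
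\item An elementary form with $\xi\omega=0$ is cuspidal.
\item If $\omega$ is linear, has depth $1$ and $\tau\omega=0$, then $\xi\omega=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Substitute $a'=b$ and $b'=a$ in the equation $D_aD_b\,\xi\omega=0$.

(2) Linearity is preserved because all the operations commute. The restriction of $\sigma\omega$ to a separating divisor with $g_1,g_2>0$ is obtained from a separating restriction of $\omega$ by applying $\sigma$ to one factor. Hence $\sigma$ preserves indecomposability, and the same argument applies to substitutions. For a linear form, $\xi\omega$ and $\tau\omega$ are linear combinations of substitutions of $\sigma\omega$.

(3) Let $g_1,g_2>0$. The K\"unneth component of bidegree $(p,0)$ can be computed by fixing any curve in the second factor. If we choose a curve with a nonseparating node, we see that this component is a pull-back of $\xi\omega$, so it is zero. The same holds for the component of bidegree $(0,p)$, and the remaining components vanish by assumption.

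(4) The form $\xi\omega(a,b)$ does not depend on $a$ and $b$. By~\eqref{eq:bridge} it does not depend on $w_1$ either, and it vanishes at $w_1=w_1'$.
\end{proof}


\section{Double ramification cycles}\label{section:DR}

In this section $g\ge 2$. On $\cC_g^I$, let $K_i$ be the relative canonical class of the $i$-th factor and let $\Delta_{ij}$ be the class of a diagonal. For a divisor $\sum c_ix_i$ of degree zero put
$$
\theta\left(\sum c_ix_i\right):=\frac12\sum_i c_i^2K_i-\sum_{i<j}c_ic_j\Delta_{ij}\in H^2(\cC_g^I).
$$
This is the pull-back of the theta class of the universal Jacobian. On $\cM_{g,I}^{\rt}$ the double ramification cycle is given by $\DR_g(c)=\theta^g/g!$, and we have the double ramification relation
\begin{gather}\label{eq:DR relation}
\theta\left(\sum c_ix_i\right)^{g+1}=0\in H^{2g+2}(\cC_g^I)
\end{gather}
(see~\cite{Hai13,GZ14,RW12}). It is a polynomial identity on the hyperplane $\sum c_i=0$. For two variables $y,z$ let
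$$
\vartheta:=\theta(y-z)=\frac{K_y+K_z}{2}+\Delta_{yz}.
$$
Then $\vartheta^{g+1}=0$. The next proposition says that the bridge relation lowers the exponent.

\begin{proposition}\label{proposition:DR}
Let $0\le s\le g$. Let $\chi$ be a form of genus $g$ whose variables include $y,z,x_1,\ldots,x_s$, and suppose that $\chi|_{x_i=y}=\chi|_{x_i=z}$ for all $i$. Apply to $\chi$ all the operators $f\mapsto f-f|_{x_i=z}$, sum the result over the permutations of $x_1,\ldots,x_s$, and denote the sum by $\widetilde\chi$. Then
$$
\vartheta^{g+1-s}\,\widetilde\chi=0\in H^*(\cC_g^I).
$$
\end{proposition}
\begin{proof}
Put $e:=g+1-s$. We add variables $u_1,\ldots,u_s$ and apply~\eqref{eq:DR relation} to the divisor
$$
\sum_{i=1}^s a_i(x_i-z)+\sum_{j=1}^s b_j(u_j-z)+c(y-z).
$$
Take the coefficient of $a_1\cdots a_sb_1\cdots b_sc^{2e}$ in $\theta^{g+1}/(g+1)!$, multiply it by $\chi$ and push it forward along the map that forgets $x_1,\ldots,x_s$. The result is zero.

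The coefficient is a sum of products of coefficients of the quadratic form $\theta$. In each product, the point $x_i$ occurs only in the unique factor that contains $a_i$. The push-forward of a holomorphic form along a variable is zero, because it has no antiholomorphic differential along the fiber. Therefore only the part of this factor that depends on $x_i$ contributes. There are three possibilities.
\begin{itemize}
\item The factor is the coefficient of $a_ic$. Its relevant part is $-(\Delta_{x_iy}-\Delta_{x_iz})$, and the push-forward along $x_i$ vanishes by assumption.
\item The factor is the coefficient of $a_ia_j$. Its relevant part is $-(\Delta_{x_ix_j}-\Delta_{x_iz})$, and the push-forward along $x_i$ replaces $\chi$ by the holomorphic form $\chi|_{x_i=z}-\chi|_{x_i=x_j}$. No other factor depends on $x_j$, so the further push-forward along $x_j$ vanishes.
\item The factor is the coefficient of $a_ib_j$. Then the push-forward along $x_i$ replaces $\chi$ by $-(\chi|_{x_i=u_j}-\chi|_{x_i=z})$.
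\end{itemize}
Hence, in a product with a nonzero contribution, the variables $a_i$ are matched bijectively with the variables $b_j$, and the remaining $e$ factors are equal to $\vartheta$. The sum over all matchings is $\frac{(-1)^s}{e!}\vartheta^e\,\widetilde\chi(u_1,\ldots,u_s)$. The proposition is proved.
\end{proof}

\begin{proposition}\label{proposition:positivity}
Let $\phi$ be a cuspidal form of genus $g$ and degree $p$ whose variables include $y$ and~$z$. Suppose that $\phi$ involves $q$ variables different from $y,z$, and that $\vartheta^e\phi=0$ in $H^*(\cC_g^I)$ for some $e\ge 1$. Then
$$
p\ge 3g+q-e.
$$
\end{proposition}
\begin{proof}
Increasing $q$ if necessary, we can assume that these variables form a maximal subset $A\subset I\setminus\{y,z\}$ involved by $\phi$. Let $B$ be its complement in $I\setminus\{y,z\}$. By maximality, the symbol of $\phi$ in $A$ does not depend on the variables from $B$. So it is a nonzero $\mbE^{\otimes q}$-valued $(p-q)$-form on an open part of $Y:=\oM_{g,\{y,z\}}$. Put
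$$
m:=\dim Y-(p-q)=3g-1-p+q.
$$
We assume that $m\ge e$ and derive a contradiction.

For $b\in B$ let $L_b$ be the pull-back of an ample class on $\oM_{g,\{b\}}$. Define a linear function on $H^{2m}(Y)$ by
$$
T(\alpha):=(\sqrt{-1})^{p^2}\int_{\oM_{g,I}}\phi\wedge\overline\phi\cdot\alpha\prod_{b\in B}L_b,
$$
where $\alpha$ is pulled back along the flat forgetful map. The form $(\sqrt{-1})^{p^2}\phi\wedge\overline\phi$ has nonnegative integral over each $p$-dimensional subvariety. Therefore $T$ is nonnegative on the product of an effective divisor and $m-1$ nef divisors.

We claim that $T(H^m)>0$ for an ample class $H$ on $Y$. If we represent the ample classes by K\"ahler forms, the integrand is nonnegative. Near a general point, choose coordinates $t_i$ on $Y$ and fiber coordinates $x_a$, $x_b$ for $a\in A$, $b\in B$. Since the symbol is nonzero, the product of $\phi\wedge\bigwedge_{b\in B}dx_b$ with some $m$ of the differentials $dt_i$ is a nonzero form of top degree. So the integrand is strictly positive there, and the claim follows.

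The class $M:=\frac12(K_y+K_z)$ on $Y$ is nef and big, because this is true for the $\psi$-class on $\oM_{g,1}$. Write $M=H+E$, where $H$ is an ample and $E$ an effective $\mathbb Q$-divisor. Since $M^m-H^m=E\sum_iM^iH^{m-1-i}$, we get $T(M^m)>0$. Denoting by $\Delta\subset Y$ the divisor of rational tails, we conclude that
\begin{gather}\label{eq:positive}
T(M^m+\Delta M^{m-1})>0.
\end{gather}

On the other hand, the self-intersection formula gives $\vartheta\Delta_{yz}=0$. Hence
$$
\vartheta^m=\vartheta M^{m-1}=M^m+\Delta_{yz}M^{m-1},
$$
and so $(M^m+\Delta M^{m-1})\phi$ vanishes on $\cM^{\rt}_{g,I}$. By~\cite{Del74}, this class is a sum of Gysin images from the normalizations of the components of the complement. The form $\overline\phi$ vanishes on these normalizations, so the projection formula gives $T(M^m+\Delta M^{m-1})=0$. This contradicts~\eqref{eq:positive}.
\end{proof}


\section{Proof of Theorem~\ref{theorem:main}}\label{section:proof}

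We will use the following known results.
\begin{itemize}
\item[(a)] There are no nonzero forms of degree $p\le 10$, in any genus~\cite{AC98,BFP24,CLP23,CLPW25}.
\item[(b)] The spaces $\oM_g$ with $2\le g\le 15$ and $\oM_{g,2}$ with $1\le g\le 9$ are rationally connected~\cite{BV05,Log03,Ver13}. In particular, they carry no nonzero forms.
\item[(c)] We have $H^i(\cM_g,\mbC)=0$ for $i>4g-5$~\cite{Har86}. By Poincar\'e duality, $H_c^j(\cM_g,\mbC)=0$ for $j\le 2g-2$.
\item[(d)] For fixed $p$ and large $g$, the group $H^p(\cM_g,\mbC)$ is spanned by monomials in the $\kappa$-classes~\cite{Har85,MW07}. In particular, $H^{p,0}(\oM_g)=0$ for $p>0$ and $g$ large.
\end{itemize}

We are going to prove that every nonzero form of genus $g\ge 1$, degree $p$ and depth $k$ satisfies
\begin{gather}\label{eq:depth}
p\ge\frac{29}{32}(2g+k).
\end{gather}
If $\omega$ has order $k$, then some $D_{x_1}\cdots D_{x_k}\omega$ is a nonzero form of depth $k$. So Theorem~\ref{theorem:main} follows from~\eqref{eq:depth} and Lemma~\ref{lemma:symbol}(3).

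The key case is the following.

\begin{proposition}\label{proposition:elementary}
Let $\omega$ be a nonzero elementary form of genus $g\ge 2$, degree $p$ and depth~$k$.
\begin{enumerate}
\item If $\tau\omega=0$ and $\omega$ has order $0$, then $p\ge 2g$.
\item If $\tau\omega=0$ and $k\ge 1$, then $p\ge 2g+k-1$.
\item If $\tau\omega\ne 0$, then $p\ge 2g+2k-3$.
\end{enumerate}
\end{proposition}

We deduce~\eqref{eq:depth} from this proposition in Section~\ref{subsection:reduction} and prove the proposition in Section~\ref{subsection:elementary}.

\subsection{Reduction to elementary forms}\label{subsection:reduction}

By~(a), a nonzero form has $p\ge 11$. Since $\frac{11}{12}>\frac{29}{32}$, inequality~\eqref{eq:depth} holds whenever
\begin{gather}\label{eq:enough}
p\ge 2g+k-1.
\end{gather}

Suppose first that $g=1$. By Lemma~\ref{lemma:symbol} we have $p\ge k$. If $p=k$, then the symbol of $\omega$ in $w_1,\ldots,w_k$ is a nonzero section of $\mbE^{\otimes k}$. It is flat for the Gauss--Manin connection, since it is a K\"unneth component of the restriction of a closed form to the fibers. This is impossible, because the period of an elliptic curve is not constant. So $p\ge k+1$, which is~\eqref{eq:enough}.

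Now suppose that $\omega$ is a counterexample to~\eqref{eq:depth}. Choose it with $g\ge 2$ minimal and then, for the given $g$ and $p$, with $k$ maximal. By the maximality of $k$, the order of $\omega$ is at most $k$.

The form $\omega$ is linear. Otherwise, by Lemma~\ref{lemma:elementary}(1), $D_aD_b\,\xi\omega$ would be a nonzero form of genus $g-1$ and depth $k+2$, and hence a counterexample of smaller genus.

The form $\omega$ is also indecomposable. Suppose that it has a nonzero component of bidegree $(p_1,p_2)$, $p_1,p_2>0$, for some splitting $g=g_1+g_2$. Then $g_1,g_2\ge 1$. For disjoint subsets $A_1,A_2\subset I$, consider the map
$$
\oM_{g_1,A_1\sqcup\{a\}}\times\oM_{g_2,A_2\sqcup\{b\}}\to\oM_{g,I}
$$
that joins $a$ and $b$ by a fixed rational curve carrying the remaining variables, or directly if there are none. Let $\omega_{A_1,A_2}$ be the component of bidegree $(p_1,p_2)$ of the pull-back of $\omega$. It does not depend on the rational curve, which may also be nodal, because forms of genus $0$ vanish. Choose $\omega_{A_1,A_2}\ne 0$ with $A_1\cup A_2$ minimal.

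The set $A_1\cup A_2$ meets each pair $\{w_i,w_i'\}$, since otherwise we could let the two points collide on the rational curve. So $|A_1|+|A_2|\ge k$. For $w\in A_1$ we have
$$
\omega_{A_1,A_2}|_{w=a}=\omega_{A_1\setminus\{w\},A_2}=0,
$$
and similarly for $A_2$ and $b$. Therefore $\prod_{w\in A_1\cup A_2}D_w\,\omega_{A_1,A_2}$ is nonzero: substituting $a$ or $b$ for the primed variables gives back $\omega_{A_1,A_2}$. Thus, for $i=1,2$, there is a nonzero form of genus~$g_i$, degree $p_i$ and depth $|A_i|$. These forms satisfy~\eqref{eq:depth}. Adding the two inequalities, we see that $\omega$ satisfies~\eqref{eq:depth}, a contradiction.

So $\omega$ is elementary. If $\tau\omega=0$, or if $k\ge 2$, then Proposition~\ref{proposition:elementary} gives~\eqref{eq:enough}. Two cases with $\tau\omega\ne 0$ remain.
\begin{itemize}
\item Let $k=1$. By Lemma~\ref{lemma:symbol}(3), $\omega$ is a sum of forms in one variable. Since $\sigma\omega\ne 0$, there is a nonzero form on $\oM_{g-1,2}$, and~(b) gives $g\ge 11$. Hence
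$$
p\ge 2g-1\ge\frac{21}{23}(2g+1)>\frac{29}{32}(2g+1).
$$
\item Let $k=0$. Then $\omega$ is pulled back from $\oM_g$, and~(b) gives $g\ge 16$. Hence
$$
p\ge 2g-3\ge\frac{29}{32}\cdot 2g.
$$
\end{itemize}
In all cases we get a contradiction. This proves~\eqref{eq:depth}, assuming Proposition~\ref{proposition:elementary}.

\subsection{Case of elementary forms}\label{subsection:elementary}

We prove the three parts of Proposition~\ref{proposition:elementary} in turn.

\medskip
\noindent\emph{Part} (1). By Lemma~\ref{lemma:symbol}(3), $\omega$ is the pull-back of a form $\omega_g$ on $\oM_g$. Since $\omega$ is linear and $\tau\omega=0$, the form $\xi\omega_g$ has order $0$. It is again elementary and is killed by $\tau$. Continuing in this way, we obtain forms $\omega_h$ on $\oM_h$, $2\le h\le g$, with $\xi\omega_h=\omega_{h-1}$. Here we put $\omega_1=\omega_0=0$; note that $\xi\omega_2=0$ by~(b).

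The argument in the proof of Lemma~\ref{lemma:elementary}(3) shows that the restriction of $\omega_h$ to $\oM_{h_1,1}\times\oM_{h_2,1}$ is $\omega_{h_1}+\omega_{h_2}$. By induction on the number of edges, for every stable graph $\Gamma$ of genus $h\le g$ the pull-back of $\omega_h$ to $\prod_v\oM_{g(v),n(v)}$ is
\begin{gather}\label{eq:graph}
\sum_{v\in V(\Gamma)}\omega_{g(v)}.
\end{gather}

Suppose that $p\le 2g-1$, and let $\partial$ be the boundary of $\oM_{g+1}$. Formula~\eqref{eq:graph}, applied to the graphs of genus $g+1$ with one edge, defines a holomorphic form on the normalization of $\partial$. Its two pull-backs to the space of curves with an ordered pair of nodes agree, since both are given by~\eqref{eq:graph}. By the weight spectral sequence of a normal crossings divisor~\cite{Del74}, this form defines an element of $\mathrm{gr}^W_pH^p(\partial)$. By~(c) we have $H_c^{p+1}(\cM_{g+1})=0$, so the restriction $H^p(\oM_{g+1})\to H^p(\partial)$ is surjective. Taking the $(p,0)$-part of a preimage, we obtain a form $\omega_{g+1}$ on $\oM_{g+1}$ that also satisfies~\eqref{eq:graph}.

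Repeating this step, we get $p$-forms $\omega_h$ with $\xi\omega_h=\omega_{h-1}$ for all $h>g$. They are nonzero, which contradicts~(d). Therefore $p\ge 2g$.

\medskip
\noindent\emph{Part} (2). By Lemma~\ref{lemma:elementary}(3),(4), the form $\omega$ is cuspidal, and by Lemma~\ref{lemma:symbol}(2) it involves $k$ variables. Add dummy variables $y,z$. Since $\vartheta^{g+1}=0$, Proposition~\ref{proposition:positivity} gives
$$
p\ge 3g+k-(g+1)=2g+k-1.
$$

\medskip
\noindent\emph{Part} (3). Let $r\ge 1$ be the largest integer with $\tau^r\omega\ne 0$. Put
$$
h:=g-r\ge 1,\qquad s:=r+k-1,\qquad f:=\sigma^r\omega(x_1,\ldots,x_{r-1},y).
$$
By the definition of $\tau$, the form $f$ involves $x_1,\ldots,x_{r-1},y$. By Lemma~\ref{lemma:symbol}(2), it involves these variables together with $w_1,\ldots,w_k$. We rename $w_1,\ldots,w_k$ as $x_r,\ldots,x_s$. Then
$$
F:=D_{x_1}\cdots D_{x_s}D_yf\ne 0.
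$$
Consider the form
\begin{gather}\label{eq:chi}
\chi:=2\,\xi\big(\sigma^{r-1}\omega\big)(y,z)=f+f|_{y=z},
\end{gather}
where the equality holds by linearity. By~\eqref{eq:bridge} we have $\chi|_{x_i=y}=\chi|_{x_i=z}$ for $1\le i\le s$. If we display only the arguments $x_i$ and $y$ of $f$, this relation reads
$$
f(y,z)-f(z,y)=f(z,z)-f(y,y).
$$
The right-hand side is killed by $D_yD_z$. Hence $F$ is invariant under the transposition of the pairs $(x_i,x_i')$ and $(y,y')$, and therefore under all permutations of the $s+1$ pairs. By Lemma~\ref{lemma:symbol}(1), we have $s+1\le h$.

If $h=1$, then $r=1$, $k=0$ and $g=2$, and the required bound is $p\ge 1$. So let $h\ge 2$. If $s=0$, then $r=1$ and $k=0$. In this case part~(2), applied to $\tau\omega$, gives $p\ge 2g-2$, which is enough.

Suppose that $s\ge 1$. Let $\widetilde\chi$ be the form of genus $h$ constructed from $\chi$ in Proposition~\ref{proposition:DR}. Let us compute its symbol in $x_1,\ldots,x_s,y$. The terms in which one of these variables has been replaced by $z$ do not contribute. So by~\eqref{eq:chi} and the symmetry of $F$, this symbol is $s!$ times the symbol of $f$. In particular, $\widetilde\chi$ involves $x_1,\ldots,x_s$.

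Let us check that $\widetilde\chi$ is cuspidal. The form $\tau^r\omega$ has depth $1$ and is killed by $\tau$, so $\xi\tau^r\omega=0$ by Lemma~\ref{lemma:elementary}(4). Therefore the form $\eta:=\xi\tau^{r-1}\omega$ is killed by $\tau$. It has depth $s\ge 1$, and the same lemma gives $\xi\eta=0$. The form $\widetilde\chi$ is a linear combination of substitutions of $\eta$. Hence it is elementary and is killed by $\xi$, and by Lemma~\ref{lemma:elementary}(3) it is cuspidal.

Proposition~\ref{proposition:DR} gives $\vartheta^{h+1-s}\widetilde\chi=0$. By Proposition~\ref{proposition:positivity},
$$
p\ge 3h+s-(h+1-s)=2h+2s-1=2g+2k-3.
$$
This finishes the proof of Proposition~\ref{proposition:elementary} and of Theorem~\ref{theorem:main}.


\section{Examples}\label{section:examples}

The weight $12$ cusp form gives an $11$-form on $\oM_{1,11}$ of order $10$. The first form in genus $2$ is a $17$-form on $\oM_{2,14}$ of order $14$ (see~\cite{Pet15,CLPW25}). In these cases the right-hand side of~\eqref{eq:depth} is equal to $10\frac78$ and $16\frac5{16}$, respectively. So both forms have the smallest degree allowed by~\eqref{eq:depth}.

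Suppose that $p\le 19$ and $g\ge 3$. Then~\eqref{eq:main} gives $2g+k\le 20$, and all these spaces $\oM_{g,k}$ are unirational~\cite{Log03,CF07,Ver13}. Therefore
$$
H^0(\oM_{g,n},\Omega^p)=0\qquad\text{for }0<p\le 19,\quad g\ge 3,\quad n\ge 0.
$$

Finally, the space $\oM_{24}$ has dimension $69$. The stable range excludes holomorphic forms on it in degrees $1\le p\le 15$, and Theorem~\ref{theorem:main} excludes them in degrees $1\le p\le 43$.


\end{document}
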